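\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathbf u}
\newcommand{\bb}{\mathbf b}
\newcommand{\bg}{\mathbf g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent Proof. }
\newcommand{\fin}{\hfill$\diamondsuit$\medskip}

\begin{document}

\title[The boundary of the Kac-Moody tensor cone]{Pitman transforms and the
boundary of the Kac-Moody tensor cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use iterated Pitman transforms to decide, for any symmetrizable Kac-Moody
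algebra and any dominant weights, however singular, whether $L(N\mu)$ occurs in
$L(N\lambda_1)\otimes\cdots\otimes L(N\lambda_r)$ for some $N$. The answer consists
of the Schubert inequalities and of one further condition on the boundary. It
follows that the conjecture of Brown and Kumar is false in general, and holds
exactly when all proper subdiagrams are of finite type.
\end{abstract}
\maketitle

\section{Introduction}
There are two quite different ways of deciding whether an irreducible
representation occurs in a tensor product. The first is to exhibit it. In
Littelmann's model \cite{L1}, \cite{L2} this means drawing a path of a given shape
inside the Weyl chamber. Biane, Bougerol and O'Connell \cite{BBO} showed that the
shape of a path is computed by iterating the transformation of Pitman's theorem on
Brownian motion along a reduced word. The second is to list the obstructions. This
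goes back to Horn's problem on sums of Hermitian matrices, solved by Klyachko
\cite{Kl} and Knutson and Tao \cite{KT}. For any semisimple Lie algebra, if the
weights may be dilated, the only obstructions are linear inequalities coming from
Schubert calculus (Berenstein and Sjamaar \cite{BS}, Belkale and Kumar \cite{BeK}).

The first method works for every symmetrizable Kac-Moody algebra $\g$, and Brown and
Kumar \cite{BrK} proposed to extend the second. Fix $r\geq2$. The tensor cone
$\Gamma$ is the set of tuples $z=(\lambda_1,\ldots,\lambda_r;\mu)$ of rational
dominant weights such that
$$L(N\mu)\subset L(N\lambda_1)\otimes\cdots\otimes L(N\lambda_r)
\quad\text{for some }N\geq1.$$
They proved that on $\Gamma$ one has
\begin{equation}\label{ineq}
\sum_j\la\lambda_j,u_j\omega_i^\vee\ra\geq\la\mu,v\omega_i^\vee\ra
\end{equation}
whenever the Schubert class $\varepsilon^v$ occurs in
$\varepsilon^{u_1}\cdots\varepsilon^{u_r}$. Their conjecture concerns an
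indecomposable $\g$ and dominant integral weights, with no $\lambda_j$ invariant
under the Weyl group and with $\sum\lambda_j-\mu$ in the root lattice. It says that
$z\in\Gamma$ as soon as (\ref{ineq}) holds for those tuples, attached to maximal
parabolic subgroups, whose coefficient in the deformed product $\odot_0$ is $1$. For
$r=2$ they checked this in types $A_1^{(1)}$ and $A_2^{(2)}$, and Ressayre \cite{Re}
proved it in all untwisted affine types. Kumar and Ressayre \cite{KR} showed, for
$r=2$ and any $\g$, that each of these inequalities defines a facet, and they record
the general conjecture as open.

The cone $\Gamma$ is not closed, so that membership of a point of its boundary
cannot be decided by continuity. In affine type the trouble is confined to invariant
weights. In indefinite type it extends to all weights with infinite stabilizer, which
include many fundamental weights. The purpose of this paper is to determine $\Gamma$
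completely, these points included.

Here is the result. Suppose that $z$ satisfies the inequalities. Those which are
equalities at $z$ reduce the problem to a Levi subalgebra, with Dynkin diagram $J$ and
weights $u_j^{-1}\lambda_j$, $v^{-1}\mu$. Take $J$ minimal. Theorem \ref{main} states
that {\it $z\in\Gamma$ if and only if, on each connected component of $J$ of infinite
type, at least two of the weights $u_j^{-1}\lambda_j$ are nontrivial.} From this we
find all the $\lambda_1,\ldots,\lambda_r$ for which the inequalities alone decide
every $\mu$. In particular the conjecture of Brown and Kumar holds for $\g$ if and
only if all proper subdiagrams are of finite type (Corollary \ref{conj}). It is thus
true in the twisted affine and strictly hyperbolic cases, and false in all the other
indefinite cases. We also obtain that membership in $\Gamma$ is decidable. We say
nothing about the size of $N$.

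The components are produced by Pitman transforms. We shoot a straight line from
$\lambda_1$ in the direction $y\lambda_2$, where $y$ is a very long element of the
Weyl group, and let the transforms fold it into the chamber. In a very short time
this billiard path changes $\lambda_1$ by a definite amount, while using up almost
none of $\lambda_2$. We stop it at a point where the remaining problem is already
solved. The transform $\PP_{y^{-1}}$ then shows that the billiard, followed by a
solution of the remaining problem, has shape $\lambda_2$. This replaces the Virasoro
algebra, which plays a similar role in affine type, and it works when the starting
point lies on infinitely many walls.

Several ingredients are borrowed. The billiard is the one used by Littelmann
\cite{L1} for the Parthasarathy--Ranga Rao--Varadarajan conjecture. The scheme of
proving local finiteness of the inequalities and then inducting through Levi
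subalgebras is Ressayre's \cite{Re}, although his proof of finiteness is specific to
affine type. Our proof of it uses folded galleries, as in \cite{GL} and \cite{KM}.
Long products of Pitman transforms in an infinite Weyl group were studied, for
another purpose, by Bougerol and Defosseux \cite{BD}.

Section 2 contains the constructions on paths. In section 3 we set up the
inequalities and the reduction to Levi subalgebras, and in section 4 we show that
locally only finitely many inequalities matter. Section 5 gives the main theorem and
its consequences. One proof from section 3 is deferred to the appendix, section 6.

\section{Pitman transforms and tensor products}
\subsection{Notation}
Let $\g$ have Dynkin diagram $I$, Cartan subalgebra $\mathfrak h$, simple roots
$\alpha_i$, coroots $\alpha_i^\vee$, Chevalley generators $e_i,f_i$ and Weyl group
$W$. We do not require $\mathfrak h$ to be minimal, so that the Levi subalgebras
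$\g_J\supset\mathfrak h$, $J\subset I$, are algebras of the same kind. Choose rational
$\omega_i^\vee\in\mathfrak h$ with $\la\alpha_k,\omega_i^\vee\ra=\delta_{ik}$. Weights
are real. We write $\gamma\geq0$ if $\gamma$ is a nonnegative combination of simple
roots, and $|\gamma|$ for the sum of the absolute values of its coefficients. If
$\lambda$ is dominant and $w\leq y$ in the Bruhat order, then $y\lambda\leq w\lambda$.

The coordinates of a weight $\lambda$ are the numbers $\la\lambda,\alpha_i^\vee\ra$.
It is {\it trivial on} $S\subset I$ if they vanish for $i\in S$, and
{\it nontrivial} if it is not trivial on $I$. A dominant weight is {\it spherical}
if its stabilizer is finite, that is, if it is nontrivial on every connected $S$ of
infinite type.

For such an $S$ we use two facts \cite[Theorem 4.3]{Kac}. First, if $\gamma\geq0$ is
supported in $S$ and its coordinates on $S$ are nonnegative, then they are zero.
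Second, there is an integral $\gamma_S\geq0$, with support $S$, all of whose
coordinates are nonpositive. Those on $S$ may be taken negative if $S$ is
indefinite. One has $w\gamma_S\geq\gamma_S$ for all $w$. There is a similar
combination $\gamma_S^\vee$ of coroots.

\begin{lemma}\label{sph}
Let $\nu$ be dominant.

({\it i}) If $\nu$ is nontrivial on a connected $S$ of infinite type, then every
$w\nu$ has a positive coordinate on $S$.

({\it ii}) Let $\gamma\geq0$ be such that $\nu-\gamma$ is dominant. Then
$\nu-\gamma$ is spherical if $\nu$ is. It is also spherical if $I$ is connected,
$\nu$ is nontrivial and $\gamma$ has support $I$.
\end{lemma}
\pf For ({\it i}), $\la w\nu,\gamma_S^\vee\ra=\la\nu,w^{-1}\gamma_S^\vee\ra\geq
\la\nu,\gamma_S^\vee\ra>0$. For ({\it ii}), suppose $\nu-\gamma$ trivial on a
connected $S$ of infinite type, and let $\gamma'$ be the part of $\gamma$ supported in
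$S$. For $i\in S$,
$$\la\gamma',\alpha_i^\vee\ra=\la\nu,\alpha_i^\vee\ra+\la\gamma'-\gamma,\alpha_i^\vee\ra$$
is a sum of two nonnegative terms, so both vanish. Hence $\nu$ is trivial on $S$, and
no vertex of the support of $\gamma$ outside $S$ is adjacent to $S$. This contradicts
either hypothesis. \fin

Let $\DD$ be the polyhedral cone of tuples $z=(\lambda_1,\ldots,\lambda_r;\mu)$ of
dominant weights such that $\beta=\sum\lambda_j-\mu$ lies in the real span of the
roots. It contains $\Gamma$.

\subsection{Paths straightened by a Pitman transform}
Paths $\eta$ are defined on $[0,1]$, start at $0$, are piecewise linear with rational
vertices, and are taken up to reparametrization. Concatenation is denoted by $*$, and
$\pi_\lambda$ is the segment from $0$ to $\lambda$. The Pitman transforms are
$$\PP_i\eta(t)=\eta(t)-\inf_{s\leq t}\la\eta(s),\alpha_i^\vee\ra\,\alpha_i .$$
They satisfy the braid relations \cite[Theorem 2.4]{BBO}, so that
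$\PP_w=\PP_{i_1}\cdots\PP_{i_l}$ does not depend on the reduced decomposition
$w=s_{i_1}\cdots s_{i_l}$. For a rational dominant weight $\lambda$ put
$$\BB_w(\lambda)=\{\eta\ |\ \PP_{w^{-1}}\eta=\pi_\lambda\}.$$

We recall the link with representations. Let $\lambda$ be dominant integral and let
$B(\lambda)$ be generated from $\pi_\lambda$ by Littelmann's operators
$\tilde e_i,\tilde f_i$. Then $L(\nu)\otimes L(\lambda)$ is the sum of the
$L(\nu+\eta(1))$, over the $\eta\in B(\lambda)$ such that $\nu+\eta$ stays dominant
\cite{L1}, \cite{L2}. The set $B(\lambda)$ is isomorphic to the crystal of
$L(\lambda)$ \cite{J}, \cite{K3}, with
$\varepsilon_i(\eta)=-\min\la\eta,\alpha_i^\vee\ra$. The Demazure crystal
$B_w(\lambda)$ consists of the elements
$\tilde f_{i_1}^{a_1}\cdots\tilde f_{i_l}^{a_l}\pi_\lambda$. It is stable under the
$\tilde e_i$ and increases with $w$ in the Bruhat order \cite[\S3.2]{K2}.

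When $\min\la\eta,\alpha_i^\vee\ra=-a$ is an integer, one has
$\PP_i\eta=\tilde e_i^{\,a}\eta$ \cite[\S2.2]{BBO}. As Pitman transforms commute with
dilations, it follows that $\eta\in\BB_w(\lambda)$ if and only if
$N\eta\in B_w(N\lambda)$ for some $N$. In particular $\BB_w(\lambda)$ increases with
$w$.

\begin{definition}
The set $\Gamma_w$ consists of the rational $z\in\DD$ for which there is
$\eta\in\BB_w(\lambda_2)$ such that $\lambda_1+\eta$ stays dominant and
$(\lambda_1+\eta(1),\lambda_3,\ldots,\lambda_r;\mu)$ belongs to the tensor cone with
$r-1$ factors. For $r=2$ the last condition means $\lambda_1+\eta(1)=\mu$.
\end{definition}
Thus $\Gamma$ is the directed union of the $\Gamma_w$. For $r=2$ these sets are
related to the Kostant--Kumar modules of \cite{KRV}.

\begin{prop}\label{convex}
Each $\Gamma_w$ is a convex cone over $\mathbb Q$. Consequently, if the vertices of a
polytope lie in $\Gamma$, all its rational points lie in one $\Gamma_w$.
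\end{prop}
\pf By induction on $r$ it suffices to treat $r=2$. Let $(\nu,\lambda;\mu)$ be
integral, and let $\nu_i$ be the coordinates of $\nu$. The lower global basis of
$L(\lambda)$ contains a basis of $f_i^aL(\lambda)$, indexed by
$\{\varepsilon_i\geq a\}$, and a basis of the Demazure module $L_w(\lambda)$, indexed
by $B_w(\lambda)$ \cite{K1}, \cite{K2}. So there is $\eta\in B_w(\lambda)$, with
$\nu+\eta$ dominant and ending at $\mu$, if and only if there is a linear form
$\varphi$ on $L(\lambda)$ with the following properties. It is supported on the weight
$\mu-\nu$, it kills all the $f_i^{\nu_i+1}L(\lambda)$, and it is nonzero on
$L_w(\lambda)$.

Given such forms $\varphi,\varphi'$ for two triples, restrict
$\varphi\otimes\varphi'$ to $L(\lambda+\lambda')\subset L(\lambda)\otimes L(\lambda')$.
By the Leibniz rule it kills the image of $f_i^{\nu_i+\nu_i'+1}$. A Demazure module is
spanned by the orbit of an extremal vector under the positive unipotent group, which
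acts through a connected algebraic group. On this orbit $\varphi\otimes\varphi'$ is a
product of two nonzero regular functions, so it is nonzero. \fin

\subsection{The billiard}
\begin{lemma}\label{straight}
If $\lambda$ is dominant and $y\in W$, then for every path $\eta$
$$\PP_{y^{-1}}(\pi_{y\lambda}*\eta)=\pi_\lambda*\PP_{y^{-1}}\eta .$$
In particular, if $\eta\in\BB_w(t'\lambda)$ and $w\leq y$, then
$\pi_{ty\lambda}*\eta\in\BB_y((t+t')\lambda)$ for rational $t,t'\geq0$.
\end{lemma}
\pf If $\la\xi,\alpha_i^\vee\ra\leq0$, the definition gives
$\PP_i(\pi_\xi*\eta)=\pi_{s_i\xi}*\PP_i\eta$. Apply this along a reduced decomposition
of $y$. \fin

Let $z\in\DD$ be rational, $y\in W$ and $0\leq\tau<1$. Let $\nu_y(\tau)$ be the
dominant weight conjugate to $\lambda_1+\tau y\lambda_2$, and put
$$z_y(\tau)=(\nu_y(\tau),(1-\tau)\lambda_2,\lambda_3,\ldots,\lambda_r;\mu).$$
\begin{prop}\label{billiard}
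The map $\tau\mapsto z_y(\tau)$ is continuous, piecewise linear and defined over
$\mathbb Q$. For each rational $\tau$ there is $x\in W$ such that
$\nu_y(\tau)=x(\lambda_1+\tau y\lambda_2)$ and
$$z_y(\tau)\in\Gamma_{xy}\ \Longrightarrow\ z\in\Gamma .$$
If $\lambda_1+\tau y\lambda_2$ is dominant one can take $x=1$.
\end{prop}
\pf Start from the path $\pi_{\lambda_1}*\pi_{\tau y\lambda_2}$. Suppose that the
current path first leaves the chamber through the wall $i$, and is straight from there
on, with direction $y'\lambda_2$. Then $\la y'\lambda_2,\alpha_i^\vee\ra<0$, so
$s_iy'<y'$, and $\PP_i$ just reflects this last piece. After at most $\ell(y)$ steps we
get a dominant path
$$\pi_{\lambda_1}*\pi_{\tau_0y_0\lambda_2}*\cdots*\pi_{\tau_ky_k\lambda_2},\qquad
y=y_0>\cdots>y_k,\qquad\textstyle\sum\tau_l=\tau .$$
After its first piece it describes $\nu_y$ on $[0,\tau]$, and it ends at
$x(\lambda_1+\tau y\lambda_2)$, where $y_k=xy$.

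Let $\eta\in\BB_{y_k}((1-\tau)\lambda_2)$ show that $z_y(\tau)\in\Gamma_{xy}$. By
repeated use of Lemma \ref{straight}, the path
$\pi_{\tau_0y_0\lambda_2}*\cdots*\pi_{\tau_ky_k\lambda_2}*\eta$ lies in
$\BB_y(\lambda_2)$. It shows that $z\in\Gamma_y$. \fin

\subsection{Long words}
The directions $y$ will come from the following lemma. Its proof uses the numbers
game, see e.g.\ \cite{Er}.
\begin{lemma}\label{word}
Let $I$ be connected of infinite type, and let $\nu,\lambda$ be nontrivial rational
dominant weights. There is a sequence $(y_n)$ in $W$ with the following properties.

({\it i}) For all $x,w\in W$ one has $xy_n\geq w$ for $n$ large.

({\it ii}) If $\la\nu,\alpha_i^\vee\ra=0$ then $\la y_n\lambda,\alpha_i^\vee\ra\geq0$.

({\it iii}) The numbers $h_n=|\lambda-y_n\lambda|$ tend to infinity, and every limit
point of $(\lambda-y_n\lambda)/h_n$ has support $I$.
\end{lemma}
\pf Start from $\nu$, run cyclically through $I$, and apply $s_i$ whenever the $i$-th
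coordinate of the current weight is positive. By Lemma \ref{sph} ({\it i}) this
produces an infinite word $i_1i_2\cdots$. Put $y_n=s_{i_1}\cdots s_{i_n}$. Since
$\la\nu,y_{n-1}\alpha_{i_n}^\vee\ra>0$, the word is reduced and none of its inversions
$y_{n-1}\alpha_{i_n}$ is orthogonal to $\nu$. So $y_n^{-1}\alpha_i$ is positive for $i$
as in ({\it ii}), which proves ({\it ii}).

Each use of a letter increases the neighbouring coordinates by an amount bounded away
from $0$. Hence, if a letter occurs infinitely often, so do its neighbours, and
therefore so do all letters. Multiplying on the left by a simple reflection adds or
deletes one letter in a reduced word. Thus $xy_n$ has a reduced word containing, in
order, all but at most $\ell(x)$ of the letters $i_1,\ldots,i_n$. This gives ({\it i}).

The orbit $W\lambda$ is discrete, and by Lemma \ref{sph} ({\it i}) it has no minimal
element. So ({\it i}) gives $h_n\to\infty$. Let $\zeta$ be a limit point. Along the
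corresponding subsequence,
$$\zeta_m:=y_m^{-1}\zeta=\lim_n(\lambda-s_{i_{m+1}}\cdots s_{i_n}\lambda)/h_n ,$$
so that $0\leq\zeta_m\leq\zeta_{m-1}$. If the coefficient of $\alpha_k$ in some
$\zeta_m$ is zero, it remains zero afterwards. At a later step with $i_{m'}=k$, the
relation $\zeta_{m'}=s_k\zeta_{m'-1}$ then forces the neighbouring coefficients to
vanish. If $\zeta$ did not have support $I$, we would reach $\zeta_m=0$, whereas
$|\zeta|=1$. \fin

\section{Schubert inequalities and Levi subalgebras}
\subsection{Generic flags}
Let $G$ be the Kac-Moody group, completed along the positive roots, with its subgroups
$B=TU$ and $B^-$ \cite[Ch.\ VI]{Ku}. For $J\subset I$ let $P_J$ be the standard
parabolic subgroup, $U_J$ the unipotent subgroup of its Levi factor, and
$h\mapsto\bar h$ the projection of $U$ on $U_J$. Let $W^J$ be the set of minimal
representatives of $W/W_J$, and let $\dot w\in G$ represent $w$.

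For $u,v\in W^J$ the cells $C_v=BvP_J/P_J$ and $C^u=B^-uP_J/P_J$ have closures $X_v$
and $X^u$. The cell $C_v$ is an affine space of dimension $\ell(v)$ and $X_v$ is
projective. With $U^u=U\cap\dot uB^-\dot u^{-1}$, the action map identifies
\begin{equation}\label{chart}
U^u\times C^u
\end{equation}
with an open subset of $G/P_J$ \cite[Lemma 7.3.10]{Ku}. The Schubert classes
$\varepsilon^w$ of $G/B$ are dual to the $[X_w]$. Those with $w\in W^J$ come from
$G/P_J$. For $\uu=(u_1,\ldots,u_r)$ write
$\varepsilon^{u_1}\cdots\varepsilon^{u_r}=\sum_vn_\uu^v\,\varepsilon^v$.

The group $U$ acts on each $X_v$ through a finite dimensional quotient, and we use the
following form of Kleiman's theorem.

\smallskip
(K) {\it For generic $\bb=(b_1,\ldots,b_r)\in U^r$, the set
$C_v\cap\bigcap_jb_jC^{u_j}\subset G/P_J$ is empty or of pure dimension
$\ell(v)-\sum\ell(u_j)$. When this number is zero, the set has $n_\uu^v$ points.}
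\smallskip

This is proved in \cite[\S4]{Re} for $r=2$, and there is no difference for larger $r$.
The first assertion is transversality in the $U$-orbit $C_v$. The second holds because
$\varepsilon^u$ lifts to a class supported on $X^u$, which is the Thom class along
$C^u$, so that each transverse point of intersection counts once. We call $\bb$
{\it very general} if (K) holds for all $J,\uu,v$. By Baire's theorem such points
exist in any nonempty Zariski open set.

Given $\bg\in G^r$, the {\it position} of $g\in G$ with respect to $\bg$ is the tuple
$(\uu;v)$ such that $g\in g_jB^-u_jB$ for all $j$ and $g\in BvB$. For $z\in\DD$ put
$$\beta(\uu;v)=\sum_ju_j^{-1}\lambda_j-v^{-1}\mu,\qquad
F^i_{\uu,v}(z)=\la\beta(\uu;v),\omega_i^\vee\ra .$$
The weight $\beta(\uu;v)$ lies in the span of the roots, and $F^i_{\uu,v}(z)$ is its
coefficient on $\alpha_i$.

\begin{definition}
A tuple of type $J$ is an element $(\uu;v)$ of $(W^J)^{r+1}$ with $n_\uu^v\neq0$. The
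Schubert inequalities are the inequalities $F^i_{\uu,v}\geq0$, for $i\in I$ and
$(\uu;v)$ of type $I\setminus\{i\}$. The length of such an inequality is $\ell(v)$.
They define a cone $\CC\subset\DD$, and $z$ is called stable if all of them are strict.
\end{definition}
The inequalities of length $0$ say that $\beta\geq0$. In finite type, $\Gamma$ is the
set of rational points of $\CC$ \cite{BS}, \cite[Theorem 22]{BeK}.

\begin{lemma}\label{generic}
Let $\bb$ be very general. Every $(\uu;v)$ with $n_\uu^v\neq0$ is the position of some
$a\dot v$, $a\in U$. Conversely, if $(\uu;v)$ is any position with respect to $\bb$,
then $\sum\ell(u_j)\leq\ell(v)$, and for each $i$ there is a Schubert inequality
$F^i_{\uu',v'}$ of length at most $\ell(v)$ such that $F^i_{\uu,v}\geq F^i_{\uu',v'}$ on
$\DD$.
\end{lemma}
\pf Only the last assertion does not follow at once from (K). Work in $G/P_J$, where
$J=I\setminus\{i\}$. We may replace $u_j,v$ by their minimal representatives. The set
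$X_v\cap\bigcap b_jX^{u_j}$ is not empty. Choose a point of it lying in cells $C_{v'}$,
$b_jC^{u_j'}$, with $\ell(v')$ minimal. Then the projective variety
$X_{v'}\cap\bigcap b_jX^{u_j'}$ is contained in the affine space $C_{v'}$, so it is
finite. By (K), $n_{\uu'}^{v'}\neq0$. Since $u_j'\geq u_j$ and $v'\leq v$, we have
$F^i_{\uu,v}\geq F^i_{\uu',v'}$. \fin

\subsection{Invariants}
Let $z$ be integral. Denote by $\xi_\mu$ a highest weight vector of $L(\mu)$, and by
$\phi_j\in L(\lambda_j)^*$ the coefficient of the highest weight vector. An embedding
$\psi:L(\mu)\to\bigotimes L(\lambda_j)$ defines a function
$$\sigma(\bg)=\la g_1\phi_1\otimes\cdots\otimes g_r\phi_r,\psi(\xi_\mu)\ra$$
on $G^r$, whose restriction to $U^r$ is a nonzero polynomial. The next lemma is the
argument of \cite[\S3]{BrK}.
\begin{lemma}\label{necessary}
If $\sigma(\bg)\neq0$, then $\beta(\uu;v)\geq0$ for every position with respect to
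$\bg$. In particular $\Gamma\subset\CC$.
\end{lemma}
\pf Let $g$ have position $(\uu;v)$. Up to nonzero scalars,
$g^{-1}g_j\phi_j=h_j\dot u_j^{-1}\phi_j$ and $g^{-1}\xi_\mu=h\dot v^{-1}\xi_\mu$, with
$h_j,h\in U$. The $j$-th form is supported on weights $\leq u_j^{-1}\lambda_j$, the
vector has weights $\geq v^{-1}\mu$, and
$\sigma(\bg)=\la\bigotimes g^{-1}g_j\phi_j,\psi(g^{-1}\xi_\mu)\ra$. For the last
assertion take $\bg$ very general and use Lemma \ref{generic}. \fin

\subsection{Reductions}
\begin{definition}
A reduction of $z\in\DD$ is a triple $(J,\uu,v)$, where $(\uu;v)$ is of type $J$ and
$\beta(\uu;v)$ is supported in $J$. We then put
$\bar z=(u_1^{-1}\lambda_1,\ldots,u_r^{-1}\lambda_r;v^{-1}\mu)$.
\end{definition}
The weights of $\bar z$ are dominant for $\g_J$. We write $\Gamma(J)$, $\CC(J)$ and
$L_J(\cdot)$ for the objects attached to $\g_J$. Every $z$ has the reduction with $J=I$.
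A reduction with $J=I\setminus\{i\}$ is the same thing as an equality in a Schubert
inequality.

Given a reduction of an integral $z$, define the degree of a weight by pairing it with
$\sum_{i\notin J}\omega_i^\vee$, and let $d$ be the degree of $v^{-1}\mu$. For $h\in U$
the form $h\dot u_j^{-1}\phi_j$ vanishes in degrees above that of $u_j^{-1}\lambda_j$, and
in that degree it depends only on $\bar h$. These degrees add up to $d$. So for
$h_j\in U$ and a weight vector $Y\in\bigotimes L(\lambda_j)$,
\begin{equation}\label{degree}
\Bigl\la\bigotimes h_j\dot u_j^{-1}\phi_j,Y\Bigr\ra=
\begin{cases}0&\text{if }\deg Y>d,\\
\bigl\la\bigotimes\bar h_j\dot u_j^{-1}\phi_j,Y\bigr\ra&\text{if }\deg Y=d.\end{cases}
\end{equation}

The following is a version, up to dilation but for any $n_\uu^v\neq0$, of the reduction
rule of Roth \cite{Ro} and Ressayre \cite[Theorem 2]{Re}, and of the multiplicativity
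of structure constants used in \cite{Re}.
\begin{prop}\label{reduction}
Let $(J,\uu,v)$ be a reduction of a rational point $z\in\DD$.

({\it i}) If $z\in\CC$ then $\bar z\in\CC(J)$. If $(J',\uu',v')$ is a reduction of
$\bar z$, then $(J',\uu\uu',vv')$ is a reduction of $z$, where $\uu\uu'=(u_ju_j')_j$.

({\it ii}) If $z\in\Gamma$ then $\bar z\in\Gamma(J)$.

({\it iii}) If $\bar z\in\Gamma(J)$ then $z\in\Gamma$.
\end{prop}
\pf Let $\bb$ be very general and let $g=a\dot v$, $a\in U$, have position $(\uu;v)$.
Write $g^{-1}b_j\in h_j\dot u_j^{-1}B^-$ with $h_j\in U$.

({\it i}) Let $(\uu';v')$ be a tuple of type $J'$ for $\g_J$. The intersection of the
corresponding closed Schubert varieties, in the full flag variety of the Levi factor, is
nonempty for generic translates by $U_J^r$. By properness it is nonempty for all of them.
So some $l$ in the Levi factor has, with respect to $(\bar h_j)$, a position $(\uu'';v'')$
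with $u_j''\geq u_j'$ and $v''\leq v'$. Since $u_j,v\in W^J$, the position of $gl$ with
respect to $\bb$ is $(\uu\uu'';vv'')$. The inequality on lengths in Lemma \ref{generic}
forces $\uu''=\uu'$ and $v''=v'$, and (K) gives $n^{vv'}_{\uu\uu'}\neq0$. Finally the
weight $\beta(\uu\uu';vv')$ of $z$ equals the weight $\beta(\uu';v')$ of $\bar z$. If
$z\in\CC$ it is $\geq0$, by Lemma \ref{generic}. Both assertions follow.

({\it ii}) After a dilation we have an embedding $\psi$, and we may suppose
$\sigma(\bb)\neq0$. The vector $Y=\psi(\dot v^{-1}\xi_\mu)$ is a highest weight vector for
$\g_J$, and by (\ref{degree})
\begin{equation}\label{split}
\Bigl\la\bigotimes\bar h_j\dot u_j^{-1}\phi_j,Y\Bigr\ra\neq0 .
\end{equation}
The module $L(\lambda_j)$ is completely reducible under $\g_J$, and its weight
$u_j^{-1}\lambda_j$ has multiplicity one. So $\bar h_j\dot u_j^{-1}\phi_j$ factors through
the projection on the summand $L_J(u_j^{-1}\lambda_j)$. Hence $Y$ has a nonzero projection
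on $\bigotimes L_J(u_j^{-1}\lambda_j)$.

Item ({\it iii}) is proved in section \ref{appendix}. \fin

\section{Local finiteness of the inequalities}
\subsection{Folding along a gallery}
Fix $\bg\in G^r$, $a\in G$ and $z\in\DD$. For $w\in W$ put $\theta_w=w\beta(\uu;v)$, where
$(\uu;v)$ is the position of $a\dot w$. Let $A$ be the closed dominant chamber of
$\mathfrak h_{\mathbb R}$.
\begin{lemma}\label{fold}
One has $\theta_{ws_i}=\theta_w-\kappa\,w\alpha_i$ with $\kappa\geq0$. If $p\in wA$, then
$\la\theta_w,p\ra=\max_{w'}\la\theta_{w'},p\ra$.
\end{lemma}
\pf On passing from $a\dot w$ to $a\dot w\dot s_i$, each entry of the position is either
multiplied by $s_i$ on the right or unchanged. In the first case its contribution to
$\theta$ stays the same. By the axioms of the Birkhoff and Bruhat decompositions, $u_j$ can
be unchanged only if $u_j\alpha_i>0$, and $v$ only if $v\alpha_i<0$. These cases contribute
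$\la\lambda_j,u_j\alpha_i^\vee\ra\geq0$ and $-\la\mu,v\alpha_i^\vee\ra\geq0$ to $\kappa$. For
the second assertion follow a minimal gallery from $w'A$ to $wA$. At each step the root
which is subtracted is nonpositive on $wA$. \fin

Now take $\bg=\bb$ very general, and a Schubert inequality $F=F^i_{\uu,v}$ of length at
least $m\geq1$. Choose $a\in U$ such that $a\dot v$ has position $(\uu;v)$. Choose a generic
point $p_0$ at which all simple roots take values in $[1,2]$. The half line
$p_0+tv\omega_i^\vee$ crosses, one at a time, the $\ell(v)$ walls which separate $A$ from
$vA$. Let $w_kA$, with $w_k=s_{i_1}\cdots s_{i_k}$, be the chamber entered at the $k$-th
crossing. Let $\kappa_k$ be the number given by Lemma \ref{fold} at that step, and let
$t>0$ and $p\in w_mA$ be the time and place of the $m$-th crossing.

The position of $a\dot w_k$ has the form $(\uu^k;w_k)$, and $\theta_1=\beta$ for the
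identity element $1\in W$. Since positive roots are at least $1$ at $p_0$, we have
$\la\theta_{w_m},p_0\ra\leq2|\beta|-\sum_{k\leq m}\kappa_k$. By Lemma \ref{fold},
$F(z)=\la\theta_v,v\omega_i^\vee\ra\geq\la\theta_{w_m},v\omega_i^\vee\ra$. Therefore
\begin{equation}\label{key}
tF(z)\geq\la\theta_{w_m},p\ra-2|\beta|+\sum_{k\leq m}\kappa_k .
\end{equation}

\subsection{A finiteness theorem}
\begin{theorem}\label{finite}
Let $z^0=(\lambda_1^0,\ldots,\lambda_r^0;\mu^0)\in\DD$.

({\it i}) If $\lambda_1^0$ and $\lambda_2^0$ are spherical, there are an integer $m$ and a
neighbourhood of $z^0$ in $\DD$ on which the Schubert inequalities of length at most $m$
imply all the others.

({\it ii}) If $I$ is connected and indefinite, and $z^0$ is rational and stable, then all
points of some neighbourhood of $z^0$ in $\DD$ are stable.
\end{theorem}
\pf Fix $R>|\beta^0|$ and consider only points with $|\beta|<R$.

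({\it i}) Suppose also that $\lambda_j-\frac12\lambda_j^0$ is dominant for $j=1,2$. If $z$
satisfies the inequalities of length at most $m$, then $\beta(\uu^m;w_m)\geq0$ by Lemma
\ref{generic}, so $\la\theta_{w_m},p\ra\geq0$. By (\ref{key}) it is enough to find $m$,
independent of $F$ and $z$, such that $\sum_{k\leq m}\kappa_k>2R$.

Call the step $k$ marked if, for $j=1$ or $2$, one has $u_j^k=u_j^{k-1}$ and
$\la\lambda_j^0,u_j^k\alpha_{i_k}^\vee\ra>0$. At a marked step $\kappa_k$ is at least half the
smallest nonzero coordinate of $\lambda_1^0,\lambda_2^0$. Suppose that none of the steps
$k+1,\ldots,k'$ is marked. Then, for $j=1,2$,
$$w_{k'}(u_j^{k'})^{-1}\lambda_j^0=w_k(u_j^k)^{-1}\lambda_j^0 ,$$
so that $u_j^{k'}$ is the product of an element of the stabilizer of $\lambda_j^0$ and of
$u_j^kw_k^{-1}w_{k'}$. Let $N_0$ bound the lengths in the two stabilizers. As
$\ell(u_j^k)\leq k$, we get $\ell(u_j^{k'})\geq k'-2k-N_0$. But
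$\ell(u_1^{k'})+\ell(u_2^{k'})\leq k'$ by Lemma \ref{generic}. Hence $k'\leq4k+2N_0$. So the
number of marked steps among the first $m$ tends to infinity with $m$, uniformly in $F$.

({\it ii}) Let $\gamma=\gamma_I$, with negative coordinates. Then $w\gamma\geq0$ and
$|w\gamma|\geq\ell(w)$ for all $w$. The numbers $F^i_{\uu,v}(z^0)$ are positive and have a
common denominator. So there is $\epsilon>0$ such that
$F^i_{\uu,v}(z^0)>\epsilon\la\gamma,\omega_i^\vee\ra$ for all Schubert inequalities. Choose
$m>2R/\epsilon$, and a neighbourhood of $z^0$ where these bounds persist for the finitely
many inequalities of length at most $m$. There $\beta(\uu^m;w_m)\geq\epsilon\gamma$ by Lemma
\ref{generic}. Consequently, for any longer inequality,
$$\la\theta_{w_m},p\ra\geq\epsilon\la w_m\gamma,p_0\ra+
\epsilon t\la v^{-1}w_m\gamma,\omega_i^\vee\ra\geq\epsilon m>2R,$$
and (\ref{key}) gives $F(z)>0$. \fin

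\section{The tensor cone}
\subsection{The main result}
\begin{theorem}\label{main}
Let $\g$ be a symmetrizable Kac-Moody algebra and $z$ a rational point of $\DD$. Let
$(J,\uu,v)$ be a reduction of $z$ with $J$ minimal for inclusion. Then $z\in\Gamma$ if and
only if

({\it i}) $z$ satisfies the Schubert inequalities, and

({\it ii}) on each connected component of $J$ of infinite type, at least two of the weights
$u_1^{-1}\lambda_1,\ldots,u_r^{-1}\lambda_r$ are nontrivial.
\end{theorem}
We shall deduce this from the following special case.
\begin{prop}\label{stable}
Let $I$ be connected of infinite type. If $z$ is rational and stable, and $\lambda_1$ and
$\lambda_2$ are nontrivial, then $z\in\Gamma$.
\end{prop}
\noindent Proof of Theorem \ref{main}. Condition ({\it i}) is necessary by Lemma
\ref{necessary}, so assume it. By Proposition \ref{reduction}, $z\in\Gamma$ if and only if
$\bar z\in\Gamma(J)$. By the same proposition and the minimality of $J$, the point $\bar z$
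is stable for $\g_J$.

In terms of $\beta$ and of the coordinates of the $\lambda_j$, both the Schubert inequalities
and the tensor product multiplicities split according to the connected components of the
diagram. We may therefore treat each component $S$ of $J$ separately. If $S$ is of finite
type, a stable rational point is in the tensor cone, by \cite{BS}, \cite{BeK}. Let $S$ be of
infinite type. If at most one weight is nontrivial on $S$, the tensor product is irreducible
for $\g_S$. Membership would then force the part of $\beta(\uu;v)$ on $S$ to vanish, contrary
to stability. If two weights are nontrivial on $S$, Proposition \ref{stable} applies, since
$\Gamma$ and $\CC$ are symmetric in the $\lambda_j$. \fin

Proposition \ref{stable} is proved in the next two subsections, by induction on $|I|$. The
argument just given uses it only for the components of $J$. So the induction hypothesis,
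with Lemma \ref{sph} ({\it i}), gives the following statement.

\smallskip
(H) {\it A rational point of $\CC$ which is not stable, and whose first two weights are
spherical, belongs to $\Gamma$.}

\subsection{Spherical weights}\label{step1}
Suppose first that $\lambda_1$ and $\lambda_2$ are spherical. Let $K$ be the rational polytope
formed by the points of $\DD$ of the form
$$(\lambda_1+\tau\lambda_2-\gamma,\,(1-\tau)\lambda_2,\,\lambda_3,\ldots,\lambda_r;\,\mu),
\qquad0\leq\tau\leq\tfrac12,\quad0\leq\gamma\leq\beta .$$
At such a point $\beta$ is replaced by $\beta-\gamma$, and the first two weights are spherical
by Lemma \ref{sph} ({\it ii}). By Theorem \ref{finite} ({\it i}) and compactness, $K\cap\CC$ is
defined in $K$ by the inequalities of length at most some $m$. Let $K'$ be the part of
$K\cap\CC$ where one of these is an equality. It is a finite union of rational polytopes, whose
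vertices are in $\Gamma$ by (H). By Proposition \ref{convex} all rational points of $K'$ lie in
one $\Gamma_w$. Enlarging $w$, we may assume that $|\lambda_2-w\lambda_2|>2|\beta|$.

The set $E=\{x\in W\,|\,\lambda_1-x\lambda_1\leq\beta\}$ is finite, because $\lambda_1$ is
rational and spherical. By Lemma \ref{word} there is $y$ such that $xy\geq w$ for all $x\in E$.
Consider the billiard $z_y(\tau)$. If $\nu_y(\tau)=x(\lambda_1+\tau y\lambda_2)$, then
$$\gamma(\tau):=\lambda_1+\tau\lambda_2-\nu_y(\tau)
=(\lambda_1-x\lambda_1)+\tau(\lambda_2-xy\lambda_2),$$
and both terms are $\geq0$. Hence $\gamma(\tau)\leq\beta$ implies $x\in E$, then $xy\geq w$, and
finally $\tau<\frac12$.

Thus $z_y(0)=z$ is stable, while $z_y(\frac12)$ violates an inequality of length $0$. Let $\tau$
be the first time at which an inequality of length at most $m$ becomes an equality. It is
rational, $\gamma(\tau)\leq\beta$, and $z_y(\tau)\in K'$. So
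$z_y(\tau)\in\Gamma_w\subset\Gamma_{xy}$, where $x$ is given by Proposition \ref{billiard}. That
proposition shows that $z\in\Gamma$.

\subsection{End of the proof of Proposition \ref{stable}}
In affine type every nontrivial dominant weight is spherical, and we are done. Let $I$ be
indefinite. We shall prove the following claim.

\smallskip
{\it If the proposition holds for all points whose first weight is spherical and whose second
weight is a positive multiple of $\lambda_2$, then it holds for $z$.}
\smallskip

This is enough. With section \ref{step1} it gives the case where $\lambda_2$ is spherical and
$\lambda_1$ is any nontrivial weight. By symmetry we get the case where $\lambda_1$ is spherical
and $\lambda_2$ is nontrivial. A second application of the claim gives the general case.

Let $\NN$ be an open neighbourhood of $z$ in $\DD$ made of stable points, as in Theorem
\ref{finite} ({\it ii}). Apply Lemma \ref{word} with $\nu=\lambda_1$ and $\lambda=\lambda_2$.
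Passing to a subsequence, we may assume that $\zeta^{(n)}=(\lambda_2-y_n\lambda_2)/h_n$ converges
to some $\zeta$, with support $I$. Fix a small rational $\epsilon>0$ and put $\tau_n=\epsilon/h_n$.
The weight
$$\lambda_1+\tau_ny_n\lambda_2=\lambda_1+\tau_n\lambda_2-\epsilon\zeta^{(n)}$$
is dominant. Indeed the positive coordinates of $\lambda_1$ remain positive because $\epsilon$ is
small, and the others are controlled by Lemma \ref{word} ({\it ii}). So the billiard meets no wall
transversally, and $z_n=z_{y_n}(\tau_n)$ converges to
$$z_\infty=(\lambda_1-\epsilon\zeta,\lambda_2,\ldots,\lambda_r;\mu).$$
This point is in $\NN$ if $\epsilon$ is small, and its first weight is spherical by Lemma
\ref{sph} ({\it ii}).

Let $\DD'\subset\DD$ be the rational polyhedral cone where the second weight is a nonnegative
multiple of $\lambda_2$. Choose a rational polytope $K\subset\NN\cap\DD'$ which is a neighbourhood of
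$z_\infty$ in $\DD'$, so small that on $K$ the first weight is spherical and the second is nonzero.
Its vertices are in $\Gamma$ by hypothesis, so its rational points lie in one $\Gamma_w$. For $n$
large we have $z_n\in K$ and $y_n\geq w$, hence $z_n\in\Gamma_{y_n}$. Proposition \ref{billiard},
with $x=1$, gives $z\in\Gamma$. \fin

\subsection{The deformed product}
Let $\rho$ be an integral weight with all coordinates equal to $1$, and let $(\uu;v)$ be of type
$I\setminus\{i\}$. The coefficient of $\varepsilon^v$ in
$\varepsilon^{u_1}\odot_0\cdots\odot_0\varepsilon^{u_r}$ is $n_\uu^v$ if
\begin{equation}\label{movable}
\sum_j\la u_j^{-1}\rho-\rho,\omega_i^\vee\ra=\la v^{-1}\rho-\rho,\omega_i^\vee\ra ,
\end{equation}
and is zero otherwise \cite[\S7]{BrK}. To compare Theorem \ref{main} with the conjecture we must
discard the other inequalities. The argument adapts the uniqueness of the destabilizing flag used
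in \cite{BeK} and \cite{Re}.
\begin{prop}\label{select}
Let $I$ be connected of infinite type. The cone $\CC$ is defined in $\DD$ by the Schubert
inequalities for which $n_\uu^v=1$ and (\ref{movable}) holds.
\end{prop}
\pf The cone $\Gamma$ contains the points with $\beta=0$ and the points
$(\rho,\ldots,\rho;r\rho-\alpha_i)$, so $\CC$ has the same dimension as $\DD$. Given
$z'\in\DD\setminus\CC$, join it to an interior point of $\CC$. The segment leaves $\CC$ at a point
where all weights are regular, and near this point $\CC$ is a rational polyhedron by Theorem
\ref{finite}. So $z'$ violates a Schubert inequality $F=F^i_{\uu,v}$ whose hyperplane is spanned by
regular rational points $z^{(1)},\ldots,z^{(N)}$ of $\CC$. These are in $\Gamma$ by Theorem
\ref{main}. After dilating them we get functions $\sigma_1,\ldots,\sigma_N$ as in section 3.2. Put
$z=\sum z^{(l)}$ and $P=P_{I\setminus\{i\}}$.

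{\it If no $\sigma_l$ vanishes at $\bg\in G^r$, then $C_v\cap\bigcap g_jC^{u_j}\subset G/P$ has at
most one point.} Suppose that it has two, which we may write $aP$ and $a\dot wP$. The function
$f(p)=\max_{w'}\la\theta_{w'},p\ra$ of Lemma \ref{fold}, attached to $z$, is convex on the Tits
cone. It is nonnegative by Lemma \ref{necessary}, and it vanishes at $\omega_i^\vee$ and at
$w\omega_i^\vee$. So it vanishes on the segment which joins them.

Modulo the centre of $\g$, two distinct cosets $w'W_{I\setminus\{k\}}$, with the same $k$ or not,
give vectors $w'\omega_k^\vee$ which are not proportional. Indeed $\gamma_I$ is positive on all these
vectors, and an orbit meets $A$ only once. The segment thus has uncountably many directions modulo
the centre. So it contains a point $w'p$, with $p\in A$ and $\la\alpha_k,p\ra>0$ for some $k\neq i$.
If $(\uu';v')$ is the position of $a\dot w'$, it follows that $F^k_{\uu',v'}(z)=0$. This form is
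nonnegative at each $z^{(l)}$, so it vanishes at each, and it is proportional to $F$. Letting only
$\mu$ vary, we find that $v'\omega_k^\vee$ and $v\omega_i^\vee$ are proportional modulo the centre.
This contradiction proves the assertion.

Taking $\bg$ very general gives $n_\uu^v=1$. Next take $h_j$ as in the proof of Proposition
\ref{reduction}, for a very general $\bb$ at which no $\sigma_l$ vanishes, and put
$g_j=\dot v\bar h_j\dot u_j^{-1}$. By (\ref{split}) no $\sigma_l$ vanishes at $\bg$, and
$g_j^{-1}\dot vP=\dot u_jP$. For $q\in C_v$ near $\dot vP$, let $\Theta_j(q)\in U^{u_j}$ be the first
coordinate of $g_j^{-1}q$ in the chart (\ref{chart}). Then $\Theta_j(q)=c_j$ means
$q\in g_jc_jC^{u_j}$. The assertion above, applied to $(g_jc_j)$, shows that $\Theta=(\Theta_j)$ is
injective near $\dot vP$.

An injective holomorphic map between manifolds of the same dimension has invertible differential.
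Moreover $\Theta$ is equivariant for the one parameter group generated by $v\omega_i^\vee$ on $C_v$ and
by $u_j\omega_i^\vee$ on $U^{u_j}$. Equating the sums of the weights on the two tangent spaces gives
(\ref{movable}). \fin

\subsection{The conjecture of Brown and Kumar}
\begin{cor}\label{conj}
Let $\g$ be indecomposable and let $\lambda_1,\ldots,\lambda_r$ be dominant integral weights. The
following are equivalent.

({\it i}) For every dominant $\mu$ with $\sum\lambda_j-\mu$ in the root lattice, the inequalities of
Brown and Kumar imply $(\lambda_1,\ldots,\lambda_r;\mu)\in\Gamma$.

({\it ii}) On every connected subdiagram of infinite type, at least two of the $\lambda_j$ are
nontrivial.

Hence the conjecture of Brown and Kumar holds for $\g$ if and only if every proper subdiagram of $I$ is
of finite type.
\end{cor}
\pf In finite type both statements hold \cite{BeK}, so let $I$ be of infinite type. If ({\it ii}) holds,
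Lemma \ref{sph} ({\it i}) shows that condition ({\it ii}) of Theorem \ref{main} is automatic. With
Proposition \ref{select} this gives ({\it i}).

Suppose that ({\it ii}) fails on $S$, and put $\mu=\sum\lambda_j-\gamma_S$, which is dominant. If
$n_\uu^v\neq0$ then $u_j\leq v$, so
$$\beta(\uu;v)=\sum_j(u_j^{-1}\lambda_j-v^{-1}\lambda_j)+v^{-1}\gamma_S\geq0 .$$
All the inequalities therefore hold. But $z$ has the reduction with $J=S$ and $u_j=v=1$. For $\g_S$ the
tensor product is irreducible, while $\gamma_S\neq0$. By Proposition \ref{reduction}, $z\notin\Gamma$.

Finally, ({\it ii}) holds for all choices of nontrivial $\lambda_j$ exactly when no proper subdiagram is of
infinite type. \fin

In the counterexamples with nontrivial $\lambda_j$ the weight $\mu$ is nontrivial too, so they also apply to
the form of the conjecture stated in \cite{KR}. For instance, in type $E_{10}$, let $\omega$ be the
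fundamental weight of the vertex outside $E_8^{(1)}$, which is the opposite of the null root of that
subdiagram. Then $(\omega,\omega;3\omega)$ satisfies all the inequalities, and $L(3N\omega)$ never occurs in
$L(N\omega)\otimes L(N\omega)$.

\begin{cor}
There is an algorithm which, given a symmetrizable Cartan matrix and a rational point $z\in\DD$, decides
whether $z\in\Gamma$.
\end{cor}
\pf Tensor product multiplicities and the numbers $n_\uu^v$ are computable. Search in parallel for an $N$
showing that $z\in\Gamma$, for a violated Schubert inequality, and for a reduction with the following
property: on some component of $J$ the weight $\beta(\uu;v)$ has a nonzero part, and at most one
$u_j^{-1}\lambda_j$ is nontrivial. Either of the last two proves that $z\notin\Gamma$. By Theorem
\ref{main} and its proof, one of the three searches ends. \fin

\section{Appendix. Proof of Proposition \ref{reduction} ({\it iii})}\label{appendix}
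After a dilation, $z$ is integral and there is a highest weight vector $Y$ for $\g_J$, of weight
$v^{-1}\mu$, in $\bigotimes L_J(u_j^{-1}\lambda_j)\subset\bigotimes L(\lambda_j)$. Put $n=n_\uu^v$. We show
that $L(n\mu)$ occurs in $\bigotimes L(n\lambda_j)$, by taking a norm over the $n$ points of the Schubert
problem.

Let $v=s_{i_1}\cdots s_{i_l}$ be reduced. Choose finite dimensional $B$-stable subspaces
$M_j\subset L(\lambda_j)$ such that $gY\in\bigotimes M_j$ for all $g\in P_{\{i_1\}}\cdots P_{\{i_l\}}$.
Replace $U$, as a space of parameters, by a $T$-stable finite dimensional quotient which acts on the $M_j$ and
on $X_v\subset G/B$. Let $\mathcal Y$ be the variety of pairs $(\bb,gB)$ such that $g$ has position $(\uu;v)$
with respect to $\bb\in U^r$. By (K), the generic fibre of $\mathcal Y\to U^r$ has $n$ points.

Let $\Delta(g)$ be the coefficient of $\dot v^{-1}\xi_\mu$ in $g^{-1}\xi_\mu$, and put
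$$\Psi(\bb,gB)=\Delta(g)\,\la b_1\phi_1\otimes\cdots\otimes b_r\phi_r,\,gY\ra .$$
Replace $g$ by $gh$, with $h\in B$, and let $\chi$ be the character $v^{-1}\mu$ of $B$. Since $Y$ is fixed by
$U_J$, the vector $hY-\chi(h)Y$ has degrees greater than $d$. By (\ref{degree}) the second factor of $\Psi$ is
multiplied by $\chi(h)$. The first is divided by $\chi(h)$, because $v^{-1}\mu$ is the lowest weight of
$g^{-1}\xi_\mu$. So $\Psi$ is a well defined regular function on $\mathcal Y$.

It does not vanish identically on any irreducible component. Indeed, write $g=a\dot v$ with
$a\in U\cap\dot vB^-\dot v^{-1}$. As $v\in W^J$, the connected group $U_J^r$ acts on $\mathcal Y$ by
$b_j\mapsto gh_jg^{-1}b_j$, and it preserves the components. By (\ref{degree}), the restriction of $\Psi$ to an
orbit is, up to a translation and a nonzero factor, the function
$(h_j)\mapsto\la\bigotimes h_j\dot u_j^{-1}\phi_j,Y\ra$. This is nonzero because
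$\bigotimes L_J(u_j^{-1}\lambda_j)$ is an irreducible highest weight module for $r$ copies of $\g_J$. Therefore
$$f(\bb)=\prod_{(\bb,gB)\in\mathcal Y}\Psi(\bb,gB)$$
defines a nonzero rational function on $U^r$.

Every point of $C_v$ has a representative $g$ in the compact set $K_{i_1}\cdots K_{i_l}$, where $K_i$ is the
image of $SU(2)$ in $P_{\{i\}}$. On this set $\Delta(g)$ and $gY$ are bounded. Hence, for generic $\bb$,
\begin{equation}\label{bound}
|f(\bb)|\leq\text{const}\cdot\prod_j\|b_j\phi_j|_{M_j}\|^n .
\end{equation}
Being locally bounded, $f$ is a polynomial, and (\ref{bound}) holds everywhere. The form $\exp(te_i)\phi_j$ is a
polynomial in $t$ of degree $\la\lambda_j,\alpha_i^\vee\ra$. So when $b_j$ is replaced by $b_j\exp(te_i)$, the
function $f$ has degree at most $n\la\lambda_j,\alpha_i^\vee\ra$ in $t$.

Polynomials on $U$ form the graded dual of the enveloping algebra of its Lie algebra. The relations
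$e_i^{\la\lambda,\alpha_i^\vee\ra+1}=0$ present the graded dual of $L(\lambda)$ as a module over this algebra
\cite[Corollary 10.4]{Kac}. The degree bounds thus mean that
$$f(\bb)=\Bigl\la\bigotimes b_j\phi_j^{(n)},Y'\Bigr\ra$$
for a unique nonzero $Y'\in\bigotimes L(n\lambda_j)$, where $\phi_j^{(n)}$ is the coefficient of the highest weight
vector of $L(n\lambda_j)$.

For $h\in U$, the function $\Psi$ is unchanged by $(\bb,g)\mapsto((hb_j),hg)$, so $Y'$ is fixed by $U$. For
$t\in T$, it is multiplied by $\beta(t)$ under $(\bb,g)\mapsto((tb_jt^{-1}),tg)$, so $Y'$ has weight
$n\sum\lambda_j-n\beta=n\mu$. By complete reducibility, $Y'$ generates a copy of $L(n\mu)$. \fin

\end{document}
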